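\documentclass{amsart}
\usepackage[margin=29mm]{geometry}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\xx{\mathfrak x}
\DeclareMathOperator\lcm{lcm}

\begin{document}
\title{The abelian groups that are dimension quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine, for every $n$, which abelian groups occur as the $n$th
  dimension quotient $\delta_n(G)/\gamma_n(G)$ of a group: they are
  those of exponent dividing $\lcm(1,\dots,n-2)$. This strengthens the
  embedding theorem of Bartholdi and Mikhailov to an isomorphism in the
  least possible degree, and replaces Sjogren's bound by the optimal one.

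  The bound comes from the denominators of the logarithm, and the
  examples from the Dynkin--Specht--Wever identity. In particular,
  elements of prime power order $p^r$ first appear in degree $p^r+2$,
  and a fifth dimension quotient may have $3$-torsion.

  The same classification holds for Lie rings, where the existence of
  elements of order $p^2$ had been left open.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
There are two classical ways of measuring how deep an element lies in a
group $G$. One counts commutators, and leads to the lower central series
$\gamma_n(G)$. The other counts factors from the augmentation ideal
$\varpi$ of the group ring $\Z G$, and leads to the \emph{dimension
subgroups} $\delta_n(G)\coloneqq G\cap(1+\varpi^n)$. One always has
$\gamma_n(G)\le\delta_n(G)$, and since Rips's example~\cite{Rips} it is
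known that the inclusion may be strict. The \emph{dimension quotients}
$\delta_n(G)/\gamma_n(G)$ are abelian~\cite{GK}, so one may ask which
abelian groups they are.

Sjogren~\cite{Sjogren} showed that their exponent is bounded in terms of
$n$. In the other direction, Bartholdi and Mikhailov~\cite[Theorem~A]{BM}
proved, using homotopy groups of spheres, that each abelian group of
bounded exponent is a \emph{subgroup} of $\delta_n(G)/\gamma_n(G)$ for
\emph{some} $G$ and $n$. We answer the question up to isomorphism, and
for each $n$ separately. Write
\[b_m\coloneqq\lcm(1,2,\dots,m).\]

\begin{mainthm}[See Theorems~\ref{thm:groupbound} and~\ref{thm:cyclic}]\label{thm:main}
  Let $n\ge3$. An abelian group $H$ is isomorphic to
  $\delta_n(G)/\gamma_n(G)$ for some group $G$ if and only if
  $b_{n-2}H=0$. If such an $H$ is finite, or is a finite $p$-group, then
  $G$ may be chosen with the same property.
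\end{mainthm}

Thus the least integer $s(n)$ such that
$\delta_n(G)^{s(n)}\subseteq\gamma_n(G)$ for all groups $G$ is
\[s(n)=\lcm(1,\dots,n-2),\]
and an $n$th dimension quotient can contain an element of prime power
order $p^r>1$ precisely when $n\ge p^r+2$. The proofs use neither
homotopy theory nor machine computation.

\subsection{Earlier work on the dimension problem}
The two series agree in free groups, by Magnus and
Witt~\cite{Magnus,Witt}, and agree in all groups for $n\le3$.
Passi's bound~\cite{Passi:1968} and Rips's example give $s(4)=2$.
Tahara~\cite{Tahara} proved that $s(5)$ divides $6$, and the alternative
$s(5)\in\{2,6\}$ is recorded in~\cite[\S1.1]{BM}.
Theorem~\ref{thm:main} decides it in favour of $6$.

For general $n$, Sjogren's theorem (see also Cliff and Hartley~\cite{CH})
says that $s(n)$ divides
\[\prod_{i=1}^{n-2}b_i^{\binom{n-2}i}.\]
This number is doubly exponential in $n$, whereas $\log b_{n-2}\sim n$
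by the prime number theorem. Sjogren's theorem implies
$\delta_n=\gamma_n$ in $p$-groups for $n\le p+1$, extending Moran's range
$n\le p$~\cite{Moran}. By Theorem~\ref{thm:main}, equality fails at
$n=p+2$ for every prime.

Odd torsion was first found in~\cite{BM}. The degree furnished by the
general construction there is at least exponential in $p$ for
$H=\Z/p$; a separate, computer-assisted example has $3$-torsion in
degree $7$. More recently, Mikhailov~\cite{Mikhailov} described
dimension quotients as boundary limits over the category of free
presentations.

\subsection{Lie rings}
For a Lie ring $A$, let $\varpi$ be the augmentation ideal of the
universal enveloping ring $U(A)$, and put
$\delta_n(A)\coloneqq\ker(A\to U(A)/\varpi^n)$. These subrings were
studied by Bartholdi and Passi, who raised the problem of finding the
optimal exponent~\cite[\S7]{BP}. Sicking~\cite{Sicking} proved the
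analogue of Sjogren's theorem. For metabelian Lie rings the exponent is
at most $2$~\cite{PS}. Ionin, Mikhailov and Petrov~\cite{IMP} proved
$[\delta_n(A),A]=\gamma_{n+1}(A)$, and showed that the dimension series
may have arbitrarily long plateaux. Elements of every prime order occur
in Lie dimension quotients by~\cite{BM}, where the case of order $p^2$
is left open. We prove:

\begin{mainthm}\label{thm:lie}
  Let $n\ge3$. An abelian group $H$ is isomorphic to
  $\delta_n(A)/\gamma_n(A)$ for some Lie ring $A$ if and only if
  $b_{n-2}H=0$. If such an $H$ is finite, then $A$ may be chosen finite.
\end{mainthm}

\subsection{Main statements and sketch of proof}
Theorems~\ref{thm:main} and~\ref{thm:lie} follow from three statements,
proven respectively in \S\ref{ss:liebound}, \S\ref{ss:groupbound}
and~\S\ref{ss:cyclic}.

\begin{thm}\label{thm:liebound}
  For every Lie ring $A$ and $n\ge3$ we have
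  $b_{n-2}\,\delta_n(A)\subseteq\gamma_n(A)$.
\end{thm}

\begin{thm}\label{thm:groupbound}
  For every group $G$ and $n\ge3$ we have
  $\delta_n(G)^{b_{n-2}}\subseteq\gamma_n(G)$.
\end{thm}

\begin{thm}\label{thm:cyclic}
  Given integers $k\ge2$ and $n\ge k+2$, there are a finite Lie ring $A$
  and a finite group $G$ with $\gamma_n(A)=0$, $\gamma_n(G)=1$ and
  \[\delta_n(A)\cong\delta_n(G)\cong\Z/k.\]
\end{thm}

For the upper bounds, we extend the logarithm of a free nilpotent group
of class $n-1$ linearly to its group ring. This map kills $\varpi^n$, so
it expresses the logarithm of an element of $\delta_n$ in terms of
relators, with denominators $1,\dots,n-1$. Once these are cleared, the
factorials in the exponential series cost nothing further. A closer look
at the top degree removes the denominator $n-1$. In Lie rings, the first
Eulerian idempotent takes the place of the logarithm.

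For Theorem~\ref{thm:cyclic}, we expand the bracket
$\alpha=[x_1,\dots,x_k]$ into words and change each word one letter at a
time, until all of them agree in their first $k-1$ letters. This writes
$\alpha$ as a sum of products, each made of one linear form $y$ and a set
$J$ of $k-1$ letters. There is a functional that takes the value $1$ on
$\alpha$, and is divisible by $k$ on every Lie bracket of such a $y$ with
its $J$.

We then push a multiple of each product into $\varpi^n$ by a relation
$\widetilde y\in d\gamma_{n-k}+\gamma_{n-k+1}$. Here $\widetilde y$ is a
rescaling of $y$, and the integer $d$ kills the largest letter of $J$
modulo $\gamma_2$. Such a relation also affects the brackets of $y$ with
other sets of letters. Suitable exponents make this harmless unless the
other set has the same largest letter as $J$, and the letters are ordered
so that in this remaining case the functional vanishes.

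The shape of these relations is that of Rips's example, as presented
in~\cite[\S1.2]{BM}. The idea of rewriting a Lie element as a sum of
associative products, and then exchanging rapidly growing coefficients
for commutator weight, is taken from~\cite{BM}. The new ingredient is the
rewriting of \S\ref{ss:words}. It produces torsion of order $k$ from a
bracket of length $k$, and it needs only two additional units of weight,
however large $k$ is.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Dimension quotients and free nilpotent objects}\label{ss:prelim}
Group commutators are $[g,h]=g^{-1}h^{-1}gh$, and all iterated brackets
are left-normed.

\begin{lem}\label{lem:formal}
  The following hold for groups, and likewise for Lie rings.
  \begin{enumerate}
  \item Homomorphisms map $\delta_n$ into $\delta_n$, and every element
    of $\delta_n(G)$ lies in $\delta_n(G_0)$ for some finitely generated
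    $G_0\le G$.
  \item If $D\triangleleft G$ and $D\le\delta_n(G)$, then
    $\delta_n(G/D)=\delta_n(G)/D$.
  \item Both $\delta_n$ and $\gamma_n$ commute with restricted direct
    products.
  \end{enumerate}
\end{lem}
\begin{proof}
  Homomorphisms map $\varpi^n$ into $\varpi^n$, and an expression for an
  element of $\varpi^n$ involves finitely many elements of $G$; this
  gives~(1). For~(2), the kernel of $\Z G\to\Z[G/D]$ is contained in
  $\varpi^n$. For~(3), apply functoriality to the inclusions of the
  factors and the projections onto them.
\end{proof}

In particular, it suffices to prove Theorems~\ref{thm:liebound}
and~\ref{thm:groupbound} for finitely generated Lie rings and groups
that are nilpotent of class at most $n-1$.

Fix an integer $c\ge2$. For a finite alphabet $X$, let
$T(X)=T_0(X)\oplus\dots\oplus T_c(X)$ be the free associative ring on $X$
modulo words of length $>c$, graded by length, and put
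$\Q T(X)=\Q\otimes T(X)$. We write $\overline v$ for the degree-one part
of $v$. Let $L(X)\subset T(X)$ be the Lie subring generated by $X$, and
let $F(X)$ be the multiplicative group generated by the $1+x$ with
$x\in X$. We use the following classical facts,
see~\cite[Part~I, Chapter~IV]{Serre} or~\cite{Reutenauer}.
\begin{itemize}
\item (Witt) $L(X)$ is the free nilpotent Lie ring of class $c$ on $X$,
  and
  \begin{equation}\label{eq:pure}
    \Q L(X)\cap T(X)=L(X).
  \end{equation}
\item (Magnus) $F(X)$ is the free nilpotent group of class $c$ on the
  $1+x$. For $g_1,\dots,g_j\in F(X)$,
  \begin{equation}\label{eq:magnus}
    [g_1,\dots,g_j]=1+[\overline{g_1},\dots,\overline{g_j}]
    +\text{terms of degree}>j.
  \end{equation}
\item (Baker--Campbell--Hausdorff) The homogeneous parts of
  $\log(\exp x\exp y)$ are Lie polynomials with rational coefficients.
  This series defines a group law on every nilpotent Lie algebra
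  over~$\Q$.
\item (Dynkin--Specht--Wever) The linear map
  $x_1\cdots x_k\mapsto[x_1,\dots,x_k]$ multiplies homogeneous Lie
  elements of degree $k$ by $k$.
\end{itemize}
By the \emph{commutative image} of an element of $T(X)$ we mean its image
in the polynomial ring $\Z[X]$, truncated above degree $c$.

\begin{lem}\label{lem:smith}
  Let $B$ be a subgroup of $T_1(X)$. Call a tuple $(v_1,\dots,v_c)$ in
  $T_1(X)$ \emph{admissible} if one of its entries lies in $B$, and let
  $I(B)\le T_c(X)$ be spanned by the products $v_1\cdots v_c$ of
  admissible tuples.
  \begin{enumerate}
  \item Every element of $I(B)\cap\Q L(X)$ is a sum of brackets
    $[v_1,\dots,v_c]$ of admissible tuples.
  \item Every element of $I(B)$ with zero commutative image is a sum of
    elements $v_1\cdots[v_i,v_{i+1}]\cdots v_c$ with $(v_1,\dots,v_c)$
    admissible.
  \end{enumerate}
\end{lem}
\begin{proof}
  After a change of basis of $T_1(X)$ we may assume
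  $B=\bigoplus_{x\in X}d_x\Z x$, with integers $d_x\ge0$. For a multiset
  $J$ of $c$ letters, let $T_J$ be spanned by the words with these
  letters, and let $d_J=\gcd(d_x:x\in J)$. Then
  $I(B)=\bigoplus_J d_JT_J$. Being a Lie element and having zero
  commutative image both pass to the components in this sum, so consider
  a non-zero element $d_Jv$ with $v\in T_J$. In case~(1), $v$ is an
  integral combination of brackets of the letters of $J$,
  by~\eqref{eq:pure}. In case~(2) its coefficients add up to zero, so it
  is an integral combination of differences of words related by an
  adjacent transposition. In both cases, conclude by writing $d_J$ as an
  integral combination of the $d_x$ with $x\in J$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:liebound}}\label{ss:liebound}
We treat Lie rings first, since no exponential is needed there. Put
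$c=n-1$ and write $A=L(X)/R$. Then $U(A)/\varpi^n$ is the quotient of
$T(X)$ by the ideal generated by $R$. Let $w\in L(X)$ belong to this
ideal; we must show $b_{c-1}w\in R$. An \emph{$R$-product of length $j$}
is a product $v_1\cdots v_j$ of elements of $L(X)$, one of which lies in
$R$.

\subsection*{First claim: \boldmath $w$ is a sum of $R$-products of length at most $c-1$}
By assumption, $w$ is a sum of $R$-products of length at most $c$. Let
$u$ be the sum of those of length $c$. A product of length $c$ depends
only on the degree-one parts of its factors, so $u\in I(\overline R)$.
The commutative image of a Lie element is a linear form, so the
commutative images of $w$ and of $w-u$ have degree at most $c-1$. Since
$u$ is homogeneous of degree $c$, its commutative image is zero. By
Lemma~\ref{lem:smith}(2), $u$ is a sum of elements
$v_1\cdots[v_i,v_{i+1}]\cdots v_c$ with some $v_l=\overline r$, $r\in R$.
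Replacing $v_l$ by $r$ does not change such an element, and exhibits it
as an $R$-product of length $c-1$.

\subsection*{Second claim: \boldmath $b_{c-1}w\in R$}
We use the first Eulerian idempotent, see~\cite{Solomon}
and~\cite[Chapter~3]{Reutenauer}. Give $\Q\langle X\rangle$ the coproduct
for which letters are primitive, with counit $\varepsilon$ and
convolution $\star$, and set
\[E=\sum_{i\ge1}\frac{(-1)^{i-1}}i(\mathrm{id}-\varepsilon)^{\star i}.\]
This linear map preserves degrees, so it acts on $\Q T(X)$. Lie elements
$v_1,\dots,v_j$ are primitive, so
\[E(v_1\cdots v_j)=E_j(v_1,\dots,v_j)\coloneqq
  \sum_{i=1}^j\frac{(-1)^{i-1}}i\sum_{(S_1,\dots,S_i)}v_{S_1}\cdots v_{S_i}.\]
Here $(S_1,\dots,S_i)$ runs over ordered partitions of $\{1,\dots,j\}$
into non-empty sets, and $v_S$ is the product of the $v_l$ with $l\in S$
in increasing order. As a polynomial in $j$ free variables, $E_j$ is the
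multilinear part of $\log(\exp v_1\cdots\exp v_j)$, hence a rational Lie
polynomial. The formula shows that $b_jE_j$ has integer coefficients, so
it is an integral Lie polynomial by~\eqref{eq:pure}. Therefore $b_jE$
maps $R$-products of length $j$ into $R$. Since $E(w)=w$, the first claim
gives $b_{c-1}w\in R$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:groupbound}}\label{ss:groupbound}
Put $c=n-1$ and $m=b_{c-1}$. Logarithms and exponentials are computed in
$\Q T(X)$, where they are finite sums. The first three claims hold for an
arbitrary finite alphabet $X$.

\subsection*{First claim: the logarithm is a polynomial map}
The next lemma says that certain maps are polynomial of degree at most
$c$ in the sense of Passi~\cite{Passi:1979}.

\begin{lem}\label{lem:poly}
  The linear extensions $\Z[F(X)]\to\Q T(X)$ of the maps
  $g\mapsto\log g$ and $g\mapsto\overline g^{\,j}$, for $1\le j\le c$,
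  vanish on $\varpi^{c+1}$.
\end{lem}
\begin{proof}
  It suffices to treat $g\mapsto(g-1)^j\in T(X)$, since $\log g$ is a
  linear combination of these, and $\overline g^{\,j}$ is the degree-$j$
  part of $(g-1)^j$. The ideal $\varpi^{c+1}$ is additively spanned by
  the elements
  \[(g_0-1)\cdots(g_c-1)=\sum_{S\subseteq\{0,\dots,c\}}(-1)^{c+1-|S|}g_S,\]
  with $g_S$ the ordered product of the $g_i$, $i\in S$. Write
  $g_i=1+v_i$ in $T(X)$. Then $(g_S-1)^j$ is obtained from the polynomial
  $((1+v_0)\cdots(1+v_c)-1)^j$ by setting $v_i=0$ for $i\notin S$. The
  alternating sum retains only the monomials involving all of
  $v_0,\dots,v_c$, and these vanish in $T(X)$.
\end{proof}

\subsection*{Second claim: the exponential is almost integral}
\begin{lem}\label{lem:exp}
  Let $\sum n_g g\in\Z[F(X)]$, and set $v=\sum n_g\log g$ and
  $S_j=\sum n_g\overline g^{\,j}$. There is a rational linear combination
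  $\eta$ of the elements $S_j^{c/j}$, with $j$ dividing $c$, such that
  $\exp(mv)-\eta\in T(X)$.
\end{lem}
\begin{proof}
  Fix a prime $p$, and let $q\ge1$ be the largest power of $p$ not
  exceeding $c-1$. Thus $q$ is the $p$-part of $m$, and $pq\ge c$. In
  \[mv=\sum_{j=1}^c(-1)^{j-1}\frac mj\sum_g n_g(g-1)^j,\]
  collect the terms with $j<q$, with $q\le j<c$, and with $j=c$. This
  gives $mv=p\alpha+\beta+\zeta$, where $\alpha,\beta\in T(X)$ have no
  constant term, and
  \[\beta=\pm\frac mqS_q+\text{terms of degree}>q,\qquad
    \zeta=\pm\frac mcS_c.\]
  Since $\zeta$ has degree $c$, we have
  $\exp(mv)=\exp(p\alpha+\beta)+\zeta$. Moreover $\zeta$ is $p$-integral
  unless $c=pq$.

  In the expansion of $(p\alpha+\beta)^l/l!$, a product with $i$ factors
  $\beta$ and $l-i$ factors $\alpha$ has coefficient $p^{l-i}/l!$. If
  $i<p$, this coefficient is $p$-integral. That is clear for $l<p$, and
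  for $l\ge p$ the $p$-adic valuation of $l!$ is at most
  \[\frac{l-1}{p-1}\le l-p+1\le l-i.\]
  If $i\ge p$, the product starts in degree at least
  $iq+l-i\ge pq\ge c$, so it vanishes unless $l=i=p$ and $c=pq$. In that
  case it contributes $\beta^p/p!=\pm(m/q)^pS_q^p/p!$.

  Hence $\exp(mv)$ is $p$-integral unless $c$ is a power of $p$. If $c$
  is not a prime power, take $\eta=0$. If $c=pq$ is a power of $p$, the
  two exceptional terms have coefficients of $p$-adic valuation $-1$. So
  there are integers $a,a'$ such that $\exp(mv)-\eta$ is $p$-integral for
  $\eta=(aS_c+a'S_q^p)/p$. Both $\exp(mv)$ and $\eta$ are integral at all
  other primes.
\end{proof}

\subsection*{Third claim: the exponential is almost a group element}
\begin{lem}\label{lem:group}
  In the situation of Lemma~\ref{lem:exp}, we have $\exp(mv)=f(1+\ell)$
  with $f\in F(X)$ and with $\ell\in\Q L(X)$ homogeneous of degree $c$.
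  Furthermore $\ell-\eta\in T_c(X)$.
\end{lem}
\begin{proof}
  Let $\mathfrak m$ be the rational Lie algebra generated by the
  $\log(1+x)$. It is the image of $\Q L(X)$ under the automorphism
  $x\mapsto\log(1+x)$ of $\Q T(X)$, which preserves lowest-degree terms.
  By the Baker--Campbell--Hausdorff formula, $\exp\mathfrak m$ is a
  group. It contains $F(X)$, and therefore also $h\coloneqq\exp(mv)$. For
  every $g\in\exp\mathfrak m$, the lowest-degree term of $g-1$ lies in
  $\Q L(X)$.

  We construct $f_1=1,f_2,\dots,f_c\in F(X)$ such that $f_j^{-1}h-1$ has
  no terms of degree $<j$. By Lemma~\ref{lem:exp}, $h$ is integral in
  degrees $<c$. So for $j<c$ the degree-$j$ part of $f_j^{-1}h$ is
  integral, and lies in $L(X)$ by~\eqref{eq:pure}. By~\eqref{eq:magnus},
  some $f'\in F(X)$ agrees with $f_j^{-1}h$ in degrees $\le j$; set
  $f_{j+1}=f_jf'$. Finally take $f=f_c$ and $\ell=f^{-1}h-1$. Then
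  $h=f+\ell$, so $\ell-\eta=(h-\eta)-f$ is integral.
\end{proof}

\subsection*{Fourth claim: \boldmath $\delta_n(G)^m=1$ for $G=F(X)/R$}
Let $w\in F(X)$ represent an element of $\delta_n(G)$. Since
$\delta_n(G)\le\delta_2(G)=\gamma_2(G)$, we may choose $w$ with
$\overline w=0$. In $\Z[F(X)]$ we have a finite sum
\begin{equation}\label{eq:w}
  w-1\equiv\sum_i n_i(r_ig_i-g_i)\pmod{\varpi^{c+1}},
  \qquad n_i\in\Z,\ r_i\in R,\ g_i\in F(X).
\end{equation}
Take a set $Y$ of new letters $y_i$. Define ring homomorphisms
$\pi,\pi_0\colon\Q T(X\sqcup Y)\to\Q T(X)$, both fixing $X$, by
$\pi(y_i)=r_i-1$ and $\pi_0(y_i)=0$. They map $F(X\sqcup Y)$ to $F(X)$,
and induce the same homomorphism $F(X\sqcup Y)\to G$.

Apply Lemmas~\ref{lem:exp} and~\ref{lem:group} over the alphabet
$X\sqcup Y$, with
\[v=\sum_i n_i\big(\log((1+y_i)g_i)-\log g_i\big),\qquad
  S_j=\sum_i n_i\big((y_i+\overline{g_i})^j-\overline{g_i}^{\,j}\big).\]
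Clearly $\pi_0(v)=0$ and $\pi_0(\eta)=0$. By~\eqref{eq:w} and
Lemma~\ref{lem:poly} we have $\pi(v)=\log w$. For the same reason, the
substitution $y_i\mapsto\overline{r_i}$ sends $S_j$ to
$\overline w^{\,j}=0$. On elements of degree $c$ this substitution agrees
with $\pi$, so $\pi(\eta)=0$. Now apply $\pi$ and $\pi_0$ to
$\exp(mv)=f(1+\ell)$, and divide. Elements of degree $c$ are central, so
\[w^m=\pi(f)\pi_0(f)^{-1}\cdot\big(1+\pi(\ell)-\pi_0(\ell)\big).\]
We have $\pi(f)\pi_0(f)^{-1}\in R$. The element $\pi(\ell)-\pi_0(\ell)$
lies in $\Q L(X)$. It also equals $(\pi-\pi_0)(\ell-\eta)$, and
$\pi-\pi_0$ sends each word of length $c$ into $I(\overline R)$; so it
lies in $I(\overline R)$. By Lemma~\ref{lem:smith}(1)
and~\eqref{eq:magnus}, $1+\pi(\ell)-\pi_0(\ell)$ is a product of
$c$-fold commutators in $F(X)$, each with an entry in $R$. Hence
$w^m\in R$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
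\section{Rewriting a bracket one letter at a time}\label{ss:words}
This section contains the combinatorial input to
Theorem~\ref{thm:cyclic}. Fix $k\ge2$; from now on we use the notation of
\S\ref{ss:prelim} with truncation above degree $k$.

Let $X$ be a totally ordered alphabet. Given $y\in T_1(X)$ and a multiset
$J$ of $k-1$ letters, let $T(y,J)\le T_k(X)$ be spanned by the products
of $y$ and the letters of $J$, taken in all orders. Let
$L(y,J)\le T(y,J)$ be spanned by the corresponding left-normed brackets.

\begin{prop}\label{prop:words}
  There are an alphabet $X=\{x_1<\dots<x_\nu\}$ with $\nu\ge k$, a finite
  family of pairs $(y_\rho,J_\rho)$ as above, called \emph{rules}, and a
  homomorphism $\phi\colon T_k(X)\to\Z$, such that:
  \begin{enumerate}
  \item $[x_1,\dots,x_k]\in\sum_\rho T(y_\rho,J_\rho)$;
  \item $\phi([x_1,\dots,x_k])=1$;
  \item $\phi(L(y_\rho,J_\rho))\subseteq k\Z$ for all $\rho$;
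  \item $\phi(T(y_\rho,J))=0$ whenever $J\ne J_\rho$ and
    $\max J=\max J_\rho$.
  \end{enumerate}
\end{prop}
\begin{proof}
  The symmetric group $\Sigma_k$ acts on $T_k(X)$ on the right, by
  $(v_1\cdots v_k)\tau=v_{\tau(1)}\cdots v_{\tau(k)}$. Define
  $\theta=\sum_\sigma\theta_\sigma\sigma\in\Z\Sigma_k$ by
  $(v_1\cdots v_k)\theta=[v_1,\dots,v_k]$. Let
  $\epsilon\colon\Z\Sigma_k\to\Z$ be the coefficient of the identity; it
  satisfies $\epsilon(ab)=\epsilon(ba)$. We have $\epsilon(\theta)=1$,
  and the Dynkin--Specht--Wever identity reads $\theta^2=k\theta$.

  The letters of $X$ are $a_1,\dots,a_k$, then $c_1,\dots,c_{k-1}$, and
  $t_i^\sigma$ for $1\le i\le k-1$ and $\sigma\in\Sigma_k$. Choose a
  total order in which, for every $\sigma$,
  \[a_1<\dots<a_k<t_1^\sigma<c_1<t_2^\sigma<c_2<\dots<t_{k-1}^\sigma<c_{k-1}.\]
  Thus $x_i=a_i$ for $i\le k$. For $\sigma\in\Sigma_k$ and
  $1\le i\le k-1$, consider the words of length $k$
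  \begin{align*}
    W_0^\sigma&=a_{\sigma(1)}\cdots a_{\sigma(k)},\\
    V_i^\sigma&=c_1\cdots c_{i-1}\,a_{\sigma(i)}\,
      a_{\sigma(i+1)}\cdots a_{\sigma(k-1)}\,t_i^\sigma,\\
    W_i^\sigma&=c_1\cdots c_{i-1}\,c_i\,
      a_{\sigma(i+1)}\cdots a_{\sigma(k-1)}\,t_i^\sigma.
  \end{align*}
  We call
  $W_0^\sigma,V_1^\sigma,W_1^\sigma,\dots,V_{k-1}^\sigma,W_{k-1}^\sigma$
  the \emph{path} of $\sigma$. Two consecutive words $w,w'$ on a path
  differ in one position, where they have letters $x,x'$. To each such
  step we attach the rule $(x-x',J)$, with $J$ the set of the other $k-1$
  letters. Note that $T(x-x',J)=(w-w')\Z\Sigma_k$. We add one
  \emph{closing rule}
  \[y_*=\sum_\sigma\theta_\sigma t_{k-1}^\sigma,\qquad
    J_*=\{c_1,\dots,c_{k-1}\}.\]
  Modulo the subgroups attached to the steps,
  \[[a_1,\dots,a_k]=\sum_\sigma\theta_\sigma W_0^\sigma
    \equiv\sum_\sigma\theta_\sigma W_{k-1}^\sigma=c_1\cdots c_{k-1}y_*,\]
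  which proves~(1).

  Define a $\Sigma_k$-equivariant homomorphism
  $\Phi\colon T_k(X)\to\Z\Sigma_k$ by $\Phi(w\tau)=\sigma\tau$ if $w$ is
  on the path of $\sigma$, and by $0$ on all other words. This is well
  defined. Indeed no word on a path has a repeated letter, and the only
  ones that share a set of letters are the $W_0^\sigma$, for which
  $W_0^\sigma\tau=W_0^{\sigma\tau}$. Put $\phi=\epsilon\circ\Phi$. Then
  $\Phi([a_1,\dots,a_k])=\theta$, which gives~(2).

  For the rule of a step, $\Phi$ vanishes on all of $T(y_\rho,J_\rho)$.
  For the closing rule, $L(y_*,J_*)$ is spanned by the elements
  $(c_1\cdots c_{k-1}y_*)\tau\theta$ with $\tau\in\Sigma_k$. On these,
  $\phi$ takes the values
  \[\epsilon(\theta\tau\theta)=\epsilon(\tau\theta^2)=k\,\epsilon(\tau\theta).\]
  This proves~(3).

  For~(4), let $x$ be a letter occurring in $y_\rho$. Let $S$ be the set
  of letters of a word on some path, with $x\in S$ and
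  $\max(S\setminus\{x\})=\max J_\rho$. It suffices to show
  $S=J_\rho\cup\{x\}$. As $J_\rho\cup\{x\}$ is such a set, we need only
  check that $S$ is unique. We use that $t_i^\sigma$ occurs in no words
  but $V_i^\sigma$ and $W_i^\sigma$.
  \begin{itemize}
  \item For the step from $W_0^\sigma$ to $V_1^\sigma$, the letter
    $\max J_\rho$ is one of the $a_j$, so $S\setminus\{x\}$ consists of
    letters $a_j$. If $x=a_{\sigma(k)}$, then $S=\{a_1,\dots,a_k\}$. If
    $x=t_1^\sigma$, the word is $V_1^\sigma$, because $W_1^\sigma$
    contains $c_1$.
  \item For the step from $V_i^\sigma$ to $W_i^\sigma$, we have
    $\max J_\rho=t_i^\sigma$ and $x\in\{a_{\sigma(i)},c_i\}$. The word is
    $V_i^\sigma$ or $W_i^\sigma$, and only one of them contains $x$.
  \item For the step from $W_i^\sigma$ to $V_{i+1}^\sigma$ with $i\ge1$,
    and for the closing rule with $i=k-1$, we have $\max J_\rho=c_i$. If
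    $x=t_i^\sigma$, the word is $W_i^\sigma$, because $V_i^\sigma$ does
    not contain $c_i$. If $x=t_{i+1}^\sigma$, the word is
    $V_{i+1}^\sigma$, because $W_{i+1}^\sigma$ contains
    $c_{i+1}>c_i$.\qedhere
  \end{itemize}
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:cyclic}}\label{ss:cyclic}
Fix $k\ge2$ and $n\ge k+2$, and take the data of
Proposition~\ref{prop:words}. In multisets we identify the letter $x_i$
with its index $i$. We first choose the parameters. Put
\[e=n-k\ge2,\qquad\kappa=k(e+1)\ge n.\]
Let $Q$ be a positive multiple of $\kappa!$ such that, after
multiplication by $Q$, the terms of degree at most $\kappa$ in
$\log(\exp x\exp y)$ and in $\log[\exp x,\exp y]$ are integral Lie
polynomials. For $1\le i\le\nu$, set
\[P=Q^\kappa,\qquad u_i=k^{k^i},\qquad K=kPu_\nu^k,\qquad
  N=K^{2\nu+1},\qquad d_i=N/K^i.\]
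Write $u_J=\prod_{j\in J}u_j$ for a multiset $J$. For a rule with
$y_\rho=\sum_i y_{\rho,i}x_i$, put
\[m_{\rho,i}=\frac{N\,y_{\rho,i}}{u_iu_{J_\rho}},\qquad
  \widetilde y_\rho=\sum_i m_{\rho,i}x_i,\qquad d_\rho=d_{\max J_\rho};
  \qquad\text{and put }m_0=\frac N{u_1\cdots u_k}.\]
The integers $m_0$ and $m_{\rho,i}$ are multiples of $N/u_\nu^k=kPd_1$,
and every $d_i$ divides $d_1$.

\subsection*{First claim: \boldmath certain relations produce an element of $\delta_n$}
\begin{lem}\label{lem:delta}
  \begin{enumerate}
  \item Let $A$ be a Lie ring with elements $g_1,\dots,g_\nu$ and
    $h_\rho\in\gamma_e(A)$ such that, for all $i$ and $\rho$,
    \[d_ig_i\in\gamma_e(A),\qquad
      \sum_i m_{\rho,i}g_i\in d_\rho h_\rho+\gamma_{e+1}(A).\]
    Then $m_0[g_1,\dots,g_k]\in\delta_n(A)$.
  \item Let $G$ be a group with elements $g_1,\dots,g_\nu$ and
    $h_\rho\in\gamma_e(G)$ such that, for all $i$ and $\rho$,
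    \[g_i^{d_i}\in\gamma_e(G),\qquad
      g_1^{m_{\rho,1}}\cdots g_\nu^{m_{\rho,\nu}}\in
      h_\rho^{d_\rho}\gamma_{e+1}(G).\]
    Then $[g_1,\dots,g_k]^{m_0}\in\delta_n(G)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Suppose that elements $\xi_i\in\varpi$, in $U(A)$ or in $\Z G$, satisfy
  \begin{equation}\label{eq:xi}
    d_i\xi_i\in\varpi^2,\qquad
    \sum_i m_{\rho,i}\xi_i\in d_\rho\varpi^e+\varpi^{e+1}.
  \end{equation}
  Then any product of $\sum_i m_{\rho,i}\xi_i$ and the $k-1$ elements
  $\xi_j$ with $j\in J_\rho$, in any order, lies in
  $\varpi^{e+k}=\varpi^n$: move the scalar $d_\rho$ to the factor with
  $j=\max J_\rho$. In other words, the homomorphism on $T_k(X)$ given by
  \[x_{i_1}\cdots x_{i_k}\mapsto
    \frac N{u_{i_1}\cdots u_{i_k}}\,\xi_{i_1}\cdots\xi_{i_k}\]
  sends each $T(y_\rho,J_\rho)$ into $\varpi^n$. By
  Proposition~\ref{prop:words}(1),
  \begin{equation}\label{eq:bracket}
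    m_0[\xi_1,\dots,\xi_k]\in\varpi^n.
  \end{equation}
  Taking $\xi_i=g_i$ proves~(1).

  For~(2), take $\xi_i=g_i-1$. We have
  $\sum_{1\le j<e}\binom{d_i}j\xi_i^j\in\varpi^e$, and in particular
  $d_i\xi_i\in\varpi^2$. Since $e!\binom{d_i}j$ is a multiple of $d_i$
  for $1\le j<e$, there is an integer polynomial $\chi_i$ with
  \[e!\,d_i\xi_i\equiv d_i\xi_i\cdot\xi_i\chi_i(\xi_i)\pmod{\varpi^e}.\]
  Iterating gives $(e!)^{e-1}d_i\xi_i\in\varpi^e$. Let $\xx$ be the
  augmentation ideal of the group ring of
  $\langle g_1,\dots,g_\nu\rangle$. It is generated by the $\xi_i$, so
  $(e!)^{e-1}d_1\xx\subseteq\varpi^e$. If $m$ is a multiple of $Pd_1$, of
  either sign, and $1\le j<n$, then
  $\binom mj=\frac mj\binom{m-1}{j-1}$ is a multiple of $(e!)^{e-1}d_1$.
  For such $m$ and $j$ we get
  \begin{equation}\label{eq:binom}
    \binom mj\xx^l\subseteq\varpi^{e+l-1}\qquad\text{for all }l\ge1.
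  \end{equation}

  In particular $m\xi_i\in\varpi^e$, and $g_i^m\equiv1+m\xi_i$ modulo
  $\varpi^{e+1}$. Since $\varpi^{2e}\subseteq\varpi^{e+1}$, the second
  hypothesis on $G$ becomes
  $\sum_i m_{\rho,i}\xi_i\equiv d_\rho(h_\rho-1)$ modulo $\varpi^{e+1}$.
  So~\eqref{eq:xi} holds, and with it~\eqref{eq:bracket}. Finally
  $f=[g_1,\dots,g_k]$ satisfies
  $f-1\in[\xi_1,\dots,\xi_k]+\xx^{k+1}$. By~\eqref{eq:binom} with
  $l=k+1$,
  \[f^{m_0}-1\equiv\sum_{1\le j<n}\binom{m_0}j(f-1)^j
    \equiv m_0[\xi_1,\dots,\xi_k]\equiv0\pmod{\varpi^n}.\qedhere\]
\end{proof}

\subsection*{Second claim: a functional is compatible with these relations}
Take a set $Z$ of new letters $z_\rho$, one for each rule. Define
subgroups of $M_1\coloneqq T_1(X\sqcup Z)$ by
\[M_2=\dots=M_e=\sum_i\Z d_ix_i+\sum_\rho\Z z_\rho,\qquad
  M_{e+1}=\sum_\rho\Z(\widetilde y_\rho-d_\rho z_\rho).\]
We have $M_{e+1}\le M_e$, because $d_i$ divides $m_{\rho,i}$. Define a
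homomorphism $\lambda\colon T_k(X\sqcup Z)\to\Q$ on words as follows.
\begin{itemize}
\item On words in $X$, put
  $\lambda(x_{i_1}\cdots x_{i_k})
  =\dfrac{u_{i_1}\cdots u_{i_k}}{kN}\,\phi(x_{i_1}\cdots x_{i_k})$.
\item Suppose a word consists of one letter $z_\rho$ and a multiset $J$
  of letters of $X$. If $\max J<\max J_\rho$, its value is obtained by
  substituting $\widetilde y_\rho/d_\rho$ for $z_\rho$ and using the
  previous formula. Otherwise its value is $0$.
\item Words with at least two occurrences of letters of $Z$ have
  value~$0$.
\end{itemize}
By Proposition~\ref{prop:words}(2),
\begin{equation}\label{eq:omega}
  \omega\coloneqq m_0[x_1,\dots,x_k]\qquad\text{satisfies}\qquad
  \lambda(\omega)=1/k.
\end{equation}

\begin{lem}\label{lem:lambda}
  Let $v_1,\dots,v_k\in M_1$.
  \begin{enumerate}
  \item If two of the entries $v_i$ lie in $M_2$, then
    $\lambda([v_1,\dots,v_k])\in P\Z$.
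  \item If one of them lies in $M_{e+1}$, then
    $\lambda([v_1,\dots,v_k])\in\Z$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $J$ be a multiset of $k-1$ letters of $X$, and let $B(v,J)$ denote
  the bracket of $v$ and these letters in some fixed order. The
  definitions give
  \begin{equation}\label{eq:value}
    \lambda(B(\widetilde y_\rho,J))
    =\frac{u_J}{k\,u_{J_\rho}}\,\phi(B(y_\rho,J)).
  \end{equation}
  This number always lies in $(P/K)\Z$, since $ku_{J_\rho}$ divides
  $K/P$. Moreover it is an integer if $\max J\ge\max J_\rho$. For equal
  maxima, this follows from Proposition~\ref{prop:words}(3) and~(4). If
  $\max J>\max J_\rho=i$, then $u_J$ is a multiple of $u_{i+1}=u_i^k$,
  which is a multiple of $ku_{J_\rho}$.

  In~(1) we may assume that two entries are among the generators
  $d_ix_i,z_\rho$ of $M_2$, and that the others are letters. If letters
  of $Z$ occur at least twice, the value is $0$. If none occurs, the
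  value is a multiple of $d_\nu^2/(kN)=K/k$, hence of $P$. Suppose that
  just one entry is a letter $z_\rho$, and let $J$ be the multiset of the
  other letters. Then some entry is $d_jx_j$ with $j\in J$. The value is
  $0$ unless $j\le\max J<\max J_\rho$. In that case $K$ divides
  $d_j/d_\rho$, and the value lies in
  $(d_j/d_\rho)(P/K)\Z\subseteq P\Z$.

  In~(2) we may assume that one entry is
  $\widetilde y_\rho-d_\rho z_\rho$ and that the others are letters. If
  one of these is in $Z$, then~(1) applies. Otherwise they form a
  multiset $J$ in $X$. If $\max J<\max J_\rho$, the two terms cancel. If
  $\max J\ge\max J_\rho$, the value is the integer~\eqref{eq:value}.
\end{proof}

\subsection*{Third claim: the Lie ring exists}
Let $L=L(X\sqcup Z)$, which is free nilpotent of class $k$. Extend
$\lambda$ linearly to $\Q L$, by $0$ in degrees less than $k$. For
$w\ge1$, let $L_{(w)}$ be spanned by the brackets $[v_1,\dots,v_l]$ with
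\[1\le l\le k,\qquad v_j\in M_{w_j},\qquad 1\le w_j\le e+1,\qquad
  w_1+\dots+w_l\ge w.\]
The Jacobi identity gives $[L_{(w)},L_{(w')}]\subseteq L_{(w+w')}$, and
$L_{(w)}=0$ for $w>\kappa$. We introduce denominators, so that the same
construction will also serve for groups:
\[H_i\coloneqq\sum_{w\ge i}Q^{i-w}L_{(w)}\subset\Q L\qquad(i\ge1).\]
These additive groups are finitely generated, $H_i$ contains $M_i$ for
$i\le e+1$, and
\begin{equation}\label{eq:H}
  [H_i,H_j]\subseteq H_{i+j},\qquad H_{i+1}\subseteq QH_i,\qquad
  H_{\kappa+1}=0,\qquad\lambda(H_n)\subseteq\Z.
\end{equation}
Only the last inclusion needs an argument. Consider a spanning bracket of
length $k$ in $L_{(w)}$, with $n\le w\le\kappa$. If two of the $w_j$
exceed $1$, its value lies in $P\Z\subseteq Q^{w-n}\Z$ by
Lemma~\ref{lem:lambda}(1). Otherwise $\sum w_j\le(k-1)+(e+1)=n$. Then
$w=n$, one entry lies in $M_{e+1}$, and Lemma~\ref{lem:lambda}(2)
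applies.

To place $H_i$ in the $i$th term of a lower central series we use
polynomial sequences, a device going back to Lazard~\cite{Lazard}; see
also Leibman~\cite{Leibman}. Form the semidirect product
$\Q L[t]\rtimes\Q\partial$, with $[f,\partial]=df/dt$, and set
\[C=C_1=\Z\partial\oplus\bigoplus_{j\ge0}H_{1+j}\frac{t^j}{j!},\qquad
  C_i=\bigoplus_{j\ge0}H_{i+j}\frac{t^j}{j!}\quad(i\ge2).\]
By~\eqref{eq:H} we have $[C_i,C_j]\subseteq C_{i+j}$,
$C_{i+1}\subseteq QC_i$ and $C_{\kappa+1}=0$. So $C$ is a Lie ring of
class at most $\kappa$, additively finitely generated, and
$\gamma_i(C)\subseteq C_i$. Also $H_i\subseteq\gamma_i(C)$, since
$v\in H_i$ is obtained from $vt^{i-1}/(i-1)!\in C$ by bracketing $i-1$
times with $\partial$.

Extend $\lambda$ to $C$ by $\lambda(f+a\partial)=\lambda(f(0))$. Choose
an integer $\mu\ge1$ with $\mu\lambda(C)\subseteq\Z$, and put
$I=C_n+\mu C$. Then
\[[I,C]\subseteq QI,\qquad\lambda(I)\subseteq\Z.\]
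The Lie ring $A_0=C/I$ is finite, and $\gamma_n(A_0)=0$. The elements
$g_i=x_i$ and $h_\rho=z_\rho$ satisfy the hypotheses of
Lemma~\ref{lem:delta}(1), because $M_i\subseteq\gamma_i(C)$. So the image
of $\omega$ lies in $\delta_n(A_0)$. By~\eqref{eq:omega}, its order is a
multiple of $k$.

The ideal $\varpi^n$ acts as zero in the adjoint representation of $A_0$,
so $\delta_n(A_0)$ is central; this is the argument
of~\cite[Theorem~B]{IMP}. A finite abelian group with an element of order
$k$ maps onto $\Z/k$. Choose therefore $D\le\delta_n(A_0)$ with quotient
$\Z/k$. By Lemma~\ref{lem:formal}(2), $A=A_0/D$ is the required Lie ring.

\subsection*{Fourth claim: the group exists}
We turn $C$ into a group by the Baker--Campbell--Hausdorff formula, as in
the correspondence between powerful Lie algebras and uniform
groups~\cite[Chapter~9]{DDMS}. For $x,y\in C$, the product
$x*y=\log(\exp x\exp y)$ differs from $x+y$ by $1/Q$ times an integral
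combination of brackets of length at least $2$. Since
$[C,C]\subseteq QC$, this defines a group $\Gamma=(C,*)$. Powers in
$\Gamma$ are multiples in $C$.

Let $B\le C$ be an additive subgroup with $[B,C]\subseteq QB$, such as
$I$ or $C_i$. For $x\in B$ and $y\in C$, the same formula shows that
$y*x$ and $x*y$ lie in $y+B$, and that $(-y)*(y+x)$ and $(y+x)*(-y)$ lie
in $B$. Hence $y*B=y+B=B*y$. So $B$ is a normal subgroup of $\Gamma$,
whose cosets are its additive cosets. In particular $G_0=\Gamma/I$ is a
finite group, with the same underlying set as $A_0$.

For $x\in C_i$ and $y\in C$, the group commutator of $x$ and $y$ lies in
$[x,y]+Q^{-1}C_{i+2}\subseteq C_{i+1}$. Thus
$\gamma_i(\Gamma)\subseteq C_i$ and $\gamma_n(G_0)=1$. Conjugation by $y$
is the additive map
\begin{equation}\label{eq:conj}
  x\mapsto x+[x,y]+\frac1{2!}[x,y,y]+\cdots,
\end{equation}
which induces the identity on each additive quotient $C_i/C_{i+1}$. So
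conjugation makes $A_0$ a $\Z G_0$-module annihilated by $\varpi^n$. It
follows that $\delta_n(G_0)$ is central in $G_0$.

Next we show $H_i\subseteq\gamma_i(\Gamma)$. Let $v\in H_i$ with
$2\le i\le\kappa$. In the polynomial $v\binom t{i-1}$, the coefficient of
$t^{i-1}/(i-1)!$ is $v$. For $j<i-1$, the coefficient of $t^j/j!$ lies in
$Q^{-1}H_i\subseteq H_{i-1}\subseteq H_{1+j}$. So $v\binom t{i-1}\in C$.
By~\eqref{eq:conj} and Taylor's formula, conjugation by $\partial$ sends
$f(t)$ to $f(t+1)$. Polynomial multiples of $v$ commute with each other,
so the group commutator of $v\binom tj$ and $\partial$ is
$v\binom t{j-1}$. After $i-1$ such commutators we reach $v$, as required.

We can now check the hypotheses of Lemma~\ref{lem:delta}(2) in $\Gamma$,
for $g_i=x_i$ and $h_\rho=z_\rho$. Both $g_i^{d_i}=d_ix_i$ and $h_\rho$
lie in $H_e\subseteq\gamma_e(\Gamma)$. For $v,v'\in H_e$ we have
\[v*v'\in v+v'+Q^{-1}H_{2e}\subseteq v+v'+H_{e+1},\]
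because $2e-1\ge e+1$. Therefore
\[h_\rho^{-d_\rho}g_1^{m_{\rho,1}}\cdots g_\nu^{m_{\rho,\nu}}
  \in\widetilde y_\rho-d_\rho z_\rho+H_{e+1}
  =H_{e+1}\subseteq\gamma_{e+1}(\Gamma).\]
Since $\Q L$ has class $k$, the $k$-fold group commutator of
$g_1,\dots,g_k$ equals their Lie bracket. So
$[g_1,\dots,g_k]^{m_0}=\omega$, and the image of $\omega$ lies in
$\delta_n(G_0)$. Its order is the same as in $A_0$, a multiple of $k$.
As before, choose $D\le\delta_n(G_0)$ with quotient $\Z/k$. This subgroup
is central, and $G=G_0/D$ is the required group.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:lie}}
The condition $b_{n-2}H=0$ is necessary by
Theorems~\ref{thm:liebound} and~\ref{thm:groupbound}.

Conversely, assume $b_{n-2}H=0$. By Pr\"ufer's theorem, an abelian group
of bounded exponent is a direct sum of cyclic
groups~\cite[Theorem~6]{Kaplansky}. So $H=\bigoplus_\alpha\Z/k_\alpha$
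for prime powers $k_\alpha>1$. A prime power dividing $b_{n-2}$ is at
most $n-2$, so Theorem~\ref{thm:cyclic} provides finite groups $G_\alpha$
with $\gamma_n(G_\alpha)=1$ and $\delta_n(G_\alpha)\cong\Z/k_\alpha$.
Each $G_\alpha$ is the direct product of its Sylow subgroups. By
Lemma~\ref{lem:formal}(3), we may replace it by its Sylow subgroup for
the prime dividing $k_\alpha$.

By the same lemma, the restricted direct product $G$ of the $G_\alpha$
has $\gamma_n(G)=1$ and $\delta_n(G)\cong H$. It is finite, or a finite
$p$-group, when $H$ is. For Theorem~\ref{thm:lie}, take the direct sum of
the Lie rings given by Theorem~\ref{thm:cyclic}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}
The first values of the optimal exponent, for groups and for Lie rings,
are
\[\begin{array}{c|ccccccccc}
    n&3&4&5&6&7&8&9&10&11\\\hline
    s(n)&1&2&6&12&60&60&420&840&2520
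  \end{array}\]
In particular an element of order $4$ first occurs in degree $6$. The
parameters in \S\ref{ss:cyclic} were chosen to keep the proof short, and
the resulting groups are very large. The rewritings behind the first two
examples, however, are easy to display.

\subsection{$k=2$}
Write $c=c_1$, and let $t,t'$ be the two letters $t_1^\sigma$. The five
rules correspond to the five summands of
\[[a_1,a_2]=a_1(a_2-t)+(a_1-c)t+c(t-t')+(c-a_2)t'+a_2(t'-a_1).\]
The functional $\phi$ is $1$ on the words $a_1a_2$, $a_1t$, $ct$, $t'a_2$
and $t'c$, and $0$ on all others. When the five products are replaced by
brackets, it takes on them the values $0,0,2,0,0$. With $n=4$ we obtain
an example of the same kind as that of Rips.

\subsection{$k=3$}
Write a permutation as its list of values $\sigma=ijl$. Its path is
\[a_ia_ja_l,\quad a_ia_jt_1^\sigma,\quad c_1a_jt_1^\sigma,\quad
  c_1a_jt_2^\sigma,\quad c_1c_2t_2^\sigma.\]
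The paths carry
$[a_1,a_2,a_3]=a_1a_2a_3-a_2a_1a_3-a_3a_1a_2+a_3a_2a_1$ to the single
product $c_1c_2y_*$, with
\[y_*=t_2^{123}-t_2^{213}-t_2^{312}+t_2^{321}.\]
We have $\phi(c_1c_2y_*)=1$. On the basis $[c_1,c_2,y_*]$,
$[c_1,y_*,c_2]$ of $L(y_*,J_*)$, the values of $\phi$ are $3$ and $0$.
With $n=5$, this yields a finite $3$-group $G$ with $\gamma_5(G)=1$ and
$\delta_5(G)\cong\Z/3$.

\begin{thebibliography}{99}
\bibitem{BM} L.~Bartholdi and R.~Mikhailov, \emph{Group and Lie algebra
  filtrations and homotopy groups of spheres}, J. Topol. \textbf{16}
  (2023), 822--853; arXiv:1805.10894. Section numbers refer to the arXiv
  version.

\bibitem{BP} L.~Bartholdi and I.~B.~S. Passi, \emph{Lie dimension
  subrings}, Internat. J. Algebra Comput. \textbf{25} (2015), 1301--1325.

\bibitem{CH} G.~Cliff and B.~Hartley, \emph{Sjogren's theorem on
  dimension subgroups}, J. Pure Appl. Algebra \textbf{47} (1987),
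  231--242.

\bibitem{DDMS} J.~D. Dixon, M.~P.~F. du Sautoy, A.~Mann and D.~Segal,
  \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press,
  1999.

\bibitem{GK} N.~Gupta and Yu.~Kuz'min, \emph{On varietal quotients
  defined by ideals generated by Fox derivatives}, J. Pure Appl. Algebra
  \textbf{78} (1992), 165--172.

\bibitem{IMP} V.~Ionin, R.~Mikhailov and T.~Petrov, \emph{Dimension
  subrings of Lie rings}, arXiv:2610.02042 (2026).

\bibitem{Kaplansky} I.~Kaplansky, \emph{Infinite abelian groups},
  University of Michigan Press, 1954.

\bibitem{Lazard} M.~Lazard, \emph{Sur les groupes nilpotents et les
  anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{71} (1954),
  101--190.

\bibitem{Leibman} A.~Leibman, \emph{Polynomial sequences in groups},
  J. Algebra \textbf{201} (1998), 189--206.

\bibitem{Magnus} W.~Magnus, \emph{\"Uber Beziehungen zwischen h\"oheren
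  Kommutatoren}, J. Reine Angew. Math. \textbf{177} (1937), 105--115.

\bibitem{Mikhailov} R.~Mikhailov, \emph{Dimension quotients as boundary
  limits: the general case}, arXiv:2608.22327 (2026).

\bibitem{Moran} S.~Moran, \emph{Dimension subgroups modulo $n$}, Proc.
  Cambridge Philos. Soc. \textbf{68} (1970), 579--582.

\bibitem{Passi:1968} I.~B.~S. Passi, \emph{Dimension subgroups},
  J. Algebra \textbf{9} (1968), 152--182.

\bibitem{Passi:1979} I.~B.~S. Passi, \emph{Group rings and their
  augmentation ideals}, Lecture Notes in Math. 715, Springer, 1979.

\bibitem{PS} I.~B.~S. Passi and T.~Sicking, \emph{Dimension quotients of
  metabelian Lie rings}, Internat. J. Algebra Comput. \textbf{27} (2017),
  251--258.

\bibitem{Reutenauer} C.~Reutenauer, \emph{Free Lie algebras}, Oxford
  University Press, 1993.

\bibitem{Rips} E.~Rips, \emph{On the fourth integer dimension subgroup},
  Israel J. Math. \textbf{12} (1972), 342--346.

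\bibitem{Serre} J.-P. Serre, \emph{Lie algebras and Lie groups}, 2nd ed.,
  Lecture Notes in Math. 1500, Springer, 1992.

\bibitem{Sicking} T.~Sicking, \emph{Dimension subrings of Lie rings},
  Ph.D. thesis, G\"ottingen University, 2020.

\bibitem{Sjogren} J.~A. Sjogren, \emph{Dimension and lower central
  subgroups}, J. Pure Appl. Algebra \textbf{14} (1979), 175--194.

\bibitem{Solomon} L.~Solomon, \emph{On the Poincar\'e--Birkhoff--Witt
  theorem}, J. Combinatorial Theory \textbf{4} (1968), 363--375.

\bibitem{Tahara} K.-I. Tahara, \emph{The augmentation quotients of group
  rings and the fifth dimension subgroups}, J. Algebra \textbf{71}
  (1981), 141--173.

\bibitem{Witt} E.~Witt, \emph{Treue Darstellung Liescher Ringe},
  J. Reine Angew. Math. \textbf{177} (1937), 152--160.
\end{thebibliography}
\end{document}
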